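\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\ind}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainA}{Theorem A}
\newtheorem*{mainB}{Theorem B}
\numberwithin{equation}{section}
\title{A capacity criterion for invariant subsets\\
of random permutations and divisors of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let \(K\) be any set of integers between \(1\) and \(n/2\). We determine,
up to factors depending only on \(\theta\), the probability that an Ewens
permutation of degree \(n\) and parameter \(\theta\) has an invariant set
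whose size lies in \(K\). The answer is the mean of a capacity of \(K\),
computed by an explicit recursion on dyadic intervals that is driven by one
Poisson random walk. It follows that the invariant sizes are
intersection-equivalent to a tree percolation in a random environment.
This gives the order of the probability that any fixed number of
permutations share an invariant size in \(K\).

The same capacity gives the order of the density of integers with a divisor
in an arbitrary union of intervals \([e^k,e^{k+1})\). It also gives a
necessary and sufficient condition for almost all integers to have a
divisor in a union of blocks \((n_k,(1+\delta_k)n_k]\), where
\(n_{k+1}>(1+c)n_k\) and the \(\delta_k\) are arbitrary. These are the
sequences with which Erd\H os illustrated his problem on sets of multiples
in 1979.
\end{abstract}

\section{Introduction}

The sizes of the invariant sets of a permutation are the subset sums of its
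cycle lengths. The logarithms of the divisors of an integer are the subset
sums of the logarithms of its prime factors. Several well-studied problems
ask whether such a random set of sums meets a target. The target is a point
in the problem of fixing a \(k\)-set, and an interval in the multiplication
table problem. For invariable generation it is the set of sizes shared by
the other permutations. For sets of multiples it is a union of blocks.
These targets have been treated by separate arguments. We prove one
estimate for the invariant sizes that is sharp up to constant factors for
every target, and we carry it over to divisors.

Fix \(\theta>0\). Under the Ewens law on \(S_n\), a permutation with \(c\)
cycles has probability proportional to \(\theta^c\). For
\(K\subseteq\N=\{1,2,\ldots\}\), let \(i_\theta(n,K)\) be the probability
that some invariant set has its size in \(K\). A \emph{Poisson profile} has
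\(Z_j\) copies of each length \(j\ge1\), where the
\(Z_j\sim\operatorname{Pois}(\theta/j)\) are independent. Its \emph{sumset}
\(\Sigma\) consists of the totals of the finite selections of copies.
Logarithms are natural, and \(x\wedge y=\min(x,y)\).

\subsection*{Main results}

A \emph{\(v\)-cell} is an interval \([j2^v,(j+1)2^v)\) with \(j\ge1\) and
\(v\ge0\). The cells \(D_\ell=[2^\ell,2^{\ell+1})\), \(\ell\ge0\), partition
\([1,\infty)\). Let \(B_1,B_2,\ldots\) be independent Poisson variables of
mean \(\theta\log2\), and put
\[
 J_v=B_1+\cdots+B_v,\qquad S_v=J_v-v,\qquad \varphi(x)=\frac{2x}{1+x}.
\]
Given weights \(\eta_k\in[0,1]\), assign to the \(0\)-cell \([k,k+1)\) the
value \(\rho=\eta_k\). To a \(v\)-cell \(I\) with halves \(I',I''\), assign
\begin{equation}\label{eq:recursion}
 \rho(I)=\varphi^{\circ B_v}\!\left(\frac{\rho(I')+\rho(I'')}2\right).
\end{equation}
In words, we average the two halves and then multiply the odds
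\(\rho/(1-\rho)\) by \(2^{B_v}\). Write
\[
 \rho_\ell=\rho(D_\ell),\qquad Q=\sum_{\ell\ge0}\rho_\ell .
\]
For a set \(K\subseteq\N\) we use the weights \(\eta_k=\ind_{\{k\in K\}}\)
and write \(Q(K)\). Lemma~\ref{lem:recursion} identifies \(\rho_\ell\) as a
capacity of \(K_\ell=K\cap D_\ell\).

\begin{mainA}[Invariant sizes in an arbitrary set]
Fix \(\theta>0\). Uniformly for \(n\ge2\) and all sets of integers
\(K\subseteq[1,n/2]\),
\[
 i_\theta(n,K)\asymp_\theta\E\bigl(1\wedge Q(K)\bigr).
\]
For every \(K\subseteq\N\), the same estimate holds for
\(\Pp(\Sigma\cap K\ne\varnothing)\). The series \(Q(K)\) converges almost
surely or diverges almost surely. In the first case \(\Sigma\cap K\) is
almost surely finite. In the second case it is almost surely infinite, and
it remains so when any finite set of lengths is removed from the profile.
\end{mainA}

Table~\ref{tab:examples} solves the recursion in four cases. For a single
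size \(k\in D_\ell\), its first row and reversal of the increments give
\begin{equation}\label{eq:point}
 i_\theta(n,\{k\})\asymp_\theta
 \E\Bigl(\sum_{v=0}^{\ell}2^{-S_v}\Bigr)^{-1}.
\end{equation}
The right side is the probability that a branching process in a random
environment, with geometric offspring of mean \(2^{B_v-1}\), survives for
\(\ell\) generations. Such processes have five classical regimes
\cite{kozlov,gkv}. Here the two boundaries are \(\theta=1/(2\log2)\) and
\(\theta=1/\log2\). This explains the five orders of magnitude found by
Burnette \cite[Theorem~B]{burnette}, which include the order
\(k^{-0.086\ldots}(\log k)^{-3/2}\) of Eberhard, Ford, and Green \cite{efg}
at \(\theta=1\).

\begin{table}[htbp]
\centering\small
\caption{Exact values of the recursion. Here \(0\le u\le\ell\).}
\label{tab:examples}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}ll@{}}
\toprule
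Target in \(D_\ell\) & \(1/\rho_\ell-1\)\\
\midrule
One point & \(\tfrac12\sum_{0\le v<\ell}2^{S_v-S_\ell}\)\\
One \(u\)-cell & \(\tfrac12\sum_{u\le v<\ell}2^{S_v-S_\ell}\)\\
The multiples of \(2^u\) & \(2^{u-\ell-1}\sum_{0\le v<u}2^{S_v-S_\ell}\)\\
Constant weight \(\eta\) & \(2^{-J_\ell}(1/\eta-1)\)\\
\bottomrule
\end{tabular}
\end{table}

Since Theorem~A is uniform in \(K\), the target may be the set of invariant
sizes of other permutations. Theorem~\ref{thm:several} gives in this way the
order of the probability that \(m\) independent permutations, with any
parameters, share an invariant size in any given set. One consequence is
that codimensions add, and that the critical case is an intersecting case.

\begin{corollary}[Common sizes in a sparse set]\label{cor:dimension}
Let \(0<\alpha\le1\) and \(K=\{\lfloor j^{1/\alpha}\rfloor:j\ge1\}\). Take
independent Poisson sumsets with parameters
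\(\theta_1,\ldots,\theta_m\in(0,1/\log2)\). Almost surely they have
infinitely many common elements in \(K\) if
\(\sum_i(1-\theta_i\log2)\le\alpha\), and finitely many otherwise.
\end{corollary}

With \(\alpha=1\) and equal parameters, this decides the boundary cases left
open in \cite{brito,burnette}. By \cite[Theorem~A]{burnette}, the least
number of Ewens permutations that invariably generate \(S_n\) with
probability bounded below, for large \(n\), is therefore
\(\lfloor(1-\theta\log2)^{-1}\rfloor+1\) for all \(\theta<1/\log2\).

We turn to integers. For \(K\subseteq(0,\infty)\), let \(\mathcal M(K)\) be
the set of positive integers with a divisor \(d\) such that \(\log d\in K\).
When \(\mathcal M(K)\) has density one, the admissible \(d\) form a
\emph{Behrend sequence}. Erd\H os \cite{erdos} asked for a criterion for
this property. He illustrated the difficulty with the blocks
\((n_k,(1+\delta_k)n_k]\), where \(n_{k+1}>(1+c)n_k\). Every such sequence
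satisfies the hypothesis of part~(ii) below.

\begin{mainB}[Divisors in blocks]
Let \(K\subseteq(0,\infty)\). Form \(Q\) with \(\theta=1\), taking
\(\eta_k\) to be the Lebesgue measure of \(K\cap[k,k+1)\).
\begin{enumerate}
\item[(i)] If \(K\) is a union of intervals \([k,k+1)\) with \(k\in\N\),
then the lower density of \(\mathcal M(K)\) is \(\asymp\E(1\wedge Q)\), with
absolute implied constants.
\item[(ii)] Suppose that each \(K\cap[k,k+1)\) is a union of at most \(C_0\)
intervals, for some fixed \(C_0\). Then \(\mathcal M(K)\) has density one if
and only if \(Q=\infty\) almost surely.
\end{enumerate}
\end{mainB}

Part~(i) and Theorem~A make the analogy between divisors and invariant sets
quantitative: the two hitting probabilities are comparable for every set of
integers. For one interval, part~(i) recovers the density case of Ford's
theorem \cite{ford} on divisors in \((y,ey]\). In part~(ii) the blocks may
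be arbitrarily short and irregularly placed. Hall and Tenenbaum \cite{ht}
found a necessary condition for block sequences, and Tenenbaum
\cite{tenenbaum} found a sufficient condition under regularity assumptions.
To our knowledge no necessary and sufficient condition was known. For
regular blocks our criterion takes a simpler form.

\begin{corollary}[Regular blocks]\label{cor:erdos}
Suppose \(n_1\ge1\), \(1+c\le n_{k+1}/n_k\le C\) with \(c>0\), and
\(1\ge\delta_1\ge\delta_2\ge\cdots>0\). Almost all integers have a divisor
in \(\bigcup_k(n_k,(1+\delta_k)n_k]\) if and only if, at \(\theta=1\),
\[
 \sum_{\ell\ge0}2^{J_\ell}\delta_{2^\ell}=\infty\quad\text{almost surely}.
\]
\end{corollary}

For example, let
\(\delta_k=k^{-\log2}\exp(-\gamma\sqrt{\log k\,\log\log\log k}\,)\) for
large \(k\). By the law of the iterated logarithm, the sequence is Behrend
for \(\gamma<\sqrt2\log2\) and is not Behrend for \(\gamma>\sqrt2\log2\).

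\subsection*{Outline of the proofs}

A new copy of length \(a\) produces a total in \(K\) when \(a\in K-\Sigma\).
We therefore estimate the size of \(K-\Sigma\). A second moment bounds it
below by the capacity, and the main point is a matching upper bound. If
\(F\) lies in an interval of length \(L\) and \(a\) is uniform on \([0,t]\)
with \(t\le L\), then \(F\cup(F-a)\) has mean size at most
\(2|F|-c|F|^2/L\). After normalization this is one application of
\(\varphi\).

To iterate this inequality we need uniform copies, arranged so that their
running total is controlled. We obtain both from the Feller coupling by
replacing each gap with a uniform part of itself. The new lengths again
form a Poisson profile. Their running totals are bounded by the positions
of the ones in the Feller sequence, and those positions have the same
intensity as the profile. Thus the upper and lower bounds involve two
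different environments with essentially the same law.

Section~\ref{sec:prelim} studies the recursion and removes the degree
\(n\). Section~\ref{sec:translates} estimates \(K-\Sigma\).
Sections~\ref{sec:sizes} and~\ref{sec:divisors} prove the results on
permutations and on integers. Section~\ref{sec:earlier} records what is
taken from earlier work.

\section{Poisson profiles and the dyadic recursion}\label{sec:prelim}

Until Section~\ref{sec:divisors}, cells are regarded as sets of integers and
implied constants may depend on \(\theta\). A \emph{witness} is a selection
of copies whose total lies in \(K\). For a Poisson process \(X\) of
intensity \(\nu\) and a nonnegative function \(f\), the Mecke formula
\cite[Chapter~4]{lp} states that
\begin{equation}\label{eq:mecke}
 \E\sum_{a\in X}f(a,X\setminus a)=\int\E f(a,X)\,d\nu(a).
\end{equation}
Here \(X\setminus a\) has one copy of \(a\) removed. Iteration gives, when
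\(\nu(U)<\infty\),
\begin{equation}\label{eq:mecke2}
 \E\sum_{Y\subseteq X\cap U}f(X\setminus Y)=e^{\nu(U)}\E f(X).
\end{equation}

For a probability measure \(\mu\) on the integers of \(D_\ell\), put
\begin{gather*}
 e_0(\mu)=\sum_k\frac{\mu(k)^2}{\eta_k},\qquad
 e_v(\mu)=2^{-v}\sum_{I\text{ a \(v\)-cell}}\mu(I)^2\quad(1\le v\le\ell),\\
 \mathcal E(\mu)=2^{-S_\ell}\Bigl(e_0(\mu)
   +\sum_{v=1}^{\ell}(2^{J_v}-2^{J_{v-1}})\,e_v(\mu)\Bigr).
\end{gather*}
We read \(0/0\) as \(0\) and \(x/0\) as \(\infty\) for \(x>0\).

\begin{lemma}[The recursion is a capacity]\label{lem:recursion}
Let \((B_v)\) be any sequence of nonnegative integers.
\begin{enumerate}
\item[(i)] Each \(\rho_\ell\) is nondecreasing in the weights. Multiplying
all weights by \(\lambda\in[0,1]\) multiplies \(\rho_\ell\) by at least
\(\lambda\). Adding one to some \(B_v\) multiplies \(\rho_\ell\) by a factor
in \([1,2]\).
\item[(ii)] We have \(1/\rho_\ell=\min_\mu\mathcal E(\mu)\).
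\end{enumerate}
\end{lemma}

\begin{proof}
The function \(\varphi\) is increasing and concave on \([0,\infty)\), with
\(\varphi(0)=0\). Hence \(\varphi(\lambda x)\le\lambda\varphi(x)\) for
\(\lambda\ge1\). Also \(x\le\varphi(x)\le 2x\wedge1\) on \([0,1]\). Part~(i)
follows by induction on the size of the cell.

For (ii), put \(c(I)=2^{-S_v}\rho(I)\) when \(I\) is a \(v\)-cell. Since
\(1/\varphi(x)-1=\frac12(1/x-1)\), the recursion becomes
\[
 \frac1{c(I)}=\frac1{c(I')+c(I'')}+(2^{J_v}-2^{J_{v-1}})2^{-v}.
\]
The first term is the minimum over \(0\le s\le1\) of
\(s^2/c(I')+(1-s)^2/c(I'')\). Taking \(s\) to be the share of \(\mu\) on
\(I'\) proves the formula by induction.
\end{proof}

By part~(i), \(\{Q=\infty\}\) is a tail event of \((B_v)\). We will also
compare environments. Suppose that \(B^{(1)}_v\le B^{(2)}_v+P_v\) for all
\(v\), where the \(P_v\) are independent Poisson variables, independent of
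\(B^{(2)}\), with total mean \(\lambda<\infty\). The corresponding series
then satisfy
\begin{equation}\label{eq:compare}
 Q^{(1)}\le2^{\sum_vP_v}Q^{(2)},\qquad
 \E(1\wedge Q^{(1)})\le e^{\lambda}\,\E(1\wedge Q^{(2)}).
\end{equation}

\begin{lemma}[Two stopping inequalities]\label{lem:stopping}
Let \((\mathcal F_\ell)\) be a filtration.
\begin{enumerate}
\item[(i)] If \(x_\ell\ge0\) is \(\mathcal F_\ell\)-measurable,
\(Y_\ell\ge0\), and \(\E(Y_\ell\mid\mathcal F_\ell)\le C\), then
\(\E(1\wedge\sum Y_\ell x_\ell)\le(1+C)\,\E(1\wedge\sum x_\ell)\).
\item[(ii)] If \(E_\ell\in\mathcal F_{\ell+1}\) and
\(p_\ell=\Pp(E_\ell\mid\mathcal F_\ell)\), then
\(\E(1\wedge\sum p_\ell)\le2\,\Pp(\bigcup E_\ell)\). Almost surely on
\(\{\sum p_\ell=\infty\}\), infinitely many \(E_\ell\) occur.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), take expectations in
\[
 1\wedge\sum_\ell Y_\ell x_\ell\le\ind_{\{\sum x_\ell>1\}}
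   +\sum_\ell Y_\ell x_\ell\ind_{\{x_0+\cdots+x_\ell\le1\}}.
\]
For (ii), let \(\tau\) be the first index at which \(E_\ell\) occurs. Then
\(\E\sum_{\ell\le\tau}p_\ell=\Pp(\tau<\infty)\), and
\(1\wedge\sum p_\ell\le\ind_{\{\tau<\infty\}}+\sum_{\ell\le\tau}p_\ell\).
The last assertion is L\'evy's extension of the Borel--Cantelli lemma.
\end{proof}

\begin{proposition}[Removing the degree]\label{prop:degree}
Uniformly for \(K\subseteq[1,n/2]\),
\[
 i_\theta(n,K)\asymp_\theta\Pp(\Sigma\cap K\ne\varnothing).
\]
\end{proposition}

\begin{proof}
Let \(Z\) be the Poisson profile restricted to lengths at most \(n\), and
let \(T\) be its total length. The Ewens cycle lengths have the law of \(Z\)
given \(T=n\), and
\[
 \Pp(T=n)=e^{-\theta\sum_{j\le n}1/j}\,
 \frac{\theta(\theta+1)\cdots(\theta+n-1)}{n!}\asymp\frac1n .
\]
Let \(H\) be the set of profiles containing a witness, and put
\(Y=\sum_{a\in Z}a\,\ind_{\{Z\setminus a\in H\}}\). If \(Z\notin H\), then
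\(Y=0\). If \(Z\in H\) and \(T=n\), the copies outside a witness have total
at least \(n/2\), so \(n/2\le Y\le n\). By \eqref{eq:mecke},
\[
 \E(Y\ind_{\{T=n\}})=\theta\sum_{a=1}^n\Pp(Z\in H,\ T=n-a)
 =\theta\,\Pp(Z\in H,\ T<n).
\]
Thus \(i_\theta(n,K)\asymp\Pp(Z\in H,\ T<n)\). This gives the upper bound.

For the lower bound put \(L=n/(1+4\theta)\). When \(Z\in H\), choose a
witness by a fixed rule. Let \(T_0\) be the total of the copies outside it
that have length at most \(L\). Removing such a copy leaves a profile in
\(H\), so \eqref{eq:mecke} gives
\(\E(T_0\ind_{\{Z\in H\}})\le\theta L\,\Pp(Z\in H)\). Hence
\(\Pp(Z\in H,\ T_0<n/2)\ge\frac12\Pp(Z\in H)\). On this event, removing all
copies longer than \(L\) outside the witness leaves a profile in \(H\) of
total less than \(n\). By \eqref{eq:mecke2} with \(U=(L,n]\), the event has
probability \(\ll\Pp(Z\in H,\ T<n)\).
\end{proof}

\section{Translates of a Poisson sumset}\label{sec:translates}

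Fix \(K\subseteq\N\). Let \(\Sigma^{(\ell)}\) be the sumset of the copies
shorter than \(2^{\ell+1}\), and put
\begin{equation}\label{eq:A}
 A=\sum_{\ell\ge0}2^{-\ell}\,|K_\ell-\Sigma^{(\ell)}|.
\end{equation}
Adding a copy to the profile multiplies \(A\) by a factor in \([1,2]\).

\subsection{The upper bound}\label{sec:upper}

Let \(\xi_1,\xi_2,\ldots\) be independent Bernoulli variables of means
\(\theta/(j-1+\theta)\). Write \(1=s_0<s_1<\cdots\) for the positions of the
ones and \(t_i=s_i-s_{i-1}\) for the gaps. By the Feller coupling
\cite{abt}, the gaps form a Poisson profile of parameter \(\theta\).
Independently give gap \(i\) a \emph{mark} \(a_i\), uniform on
\(\{0,\ldots,t_i\}\). Since
\[
 \sum_{t\ge j}\frac\theta t\cdot\frac1{t+1}=\frac\theta j,
\]
the positive marks also form a Poisson profile. In this subsection
\(\Sigma\) is their sumset.

Say that gap \(i\) has \emph{rank} \(v\) if \(2^{v-1}<s_i\le2^v\). Let
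\(B'_v\) count the gaps of rank \(v\), and form \(\rho'\) and \(Q'\) from
these counts. Let \(\Sigma'_v\) be the sumset of the marks of rank at most
\(v\). The gaps of rank at most \(v\) have total less than \(2^v\), and so
do their marks.

We may write \(\xi_j=1\wedge P_j\), where \(P_j\) is Poisson of mean
\(\log(1+\theta/(j-1))\le\theta/(j-1)\) for \(j\ge2\). Hence the \(B'_v\)
are dominated by independent Poisson variables of means
\(\theta(\log2+2^{-v})\). By \eqref{eq:compare},
\begin{equation}\label{eq:Qprime}
 \E(1\wedge Q')\le e^\theta\,\E(1\wedge Q),
\end{equation}
and \(Q'\) is almost surely finite whenever \(Q\) is.

\begin{lemma}[Forced overlaps]\label{lem:overlap}
For every \(\ell\ge0\),
\[
 \E\bigl(|K_\ell-\Sigma'_\ell|\bigm|(\xi_j)\bigr)
 \le12\cdot2^\ell\rho'_\ell .
\]
\end{lemma}

\begin{proof}
Let \(F\) be a set contained in \(2^{v+1}\) consecutive integers, and let
\(a\) be uniform on \(\{0,\ldots,t\}\), where \(t<2^v\). Cover \(F\) by at
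most \(3\cdot2^v/(t+1)\) disjoint runs of \(t+1\) integers. By
Cauchy--Schwarz, at least \((t+1)|F|^2/(3\cdot2^v)\) ordered pairs
\((y,z)\in F^2\) lie in a common run. At least half of these have
\(0\le z-y\le t\). Therefore
\begin{equation}\label{eq:overlap}
 \E|F\cap(F-a)|\ge\frac{|F|^2}{6\cdot2^v}.
\end{equation}
With \(x=|F|/(12\cdot2^v)\), it follows that
\begin{equation}\label{eq:step}
 \frac{\E|F\cup(F-a)|}{12\cdot2^v}\le2x-2x^2\le\varphi(x).
\end{equation}

Condition on \((\xi_j)\). For a \(v\)-cell \(I\), put
\(F_I=(K\cap I)-\Sigma'_v\). We show by induction that
\(\E|F_I|\le12\cdot2^v\rho'(I)\). This is clear for \(v=0\). For \(v\ge1\),
the set \(F_I\) is obtained from \(F_{I'}\cup F_{I''}\) by applying
\(F\mapsto F\cup(F-a_i)\) once for each gap of rank \(v\). Every set that
occurs is contained in \(2^{v+1}\) consecutive integers, and each new mark
is independent of the current set. At the start,
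\[
 \frac{\E|F_{I'}\cup F_{I''}|}{12\cdot2^v}
 \le\frac{\rho'(I')+\rho'(I'')}2 .
\]
Now apply \eqref{eq:step} and Jensen's inequality \(B'_v\) times. The
result is the recursion \eqref{eq:recursion}.
\end{proof}

The last displayed inequality ignores every overlap between the two halves.
For this reason it does not matter that both halves use the same marks.

A gap of high rank may still have a small mark. The next lemma controls
such marks.

\begin{lemma}[Late gaps]\label{lem:late}
Fix an integer \(C\ge1\). Let \(N_\ell\) count the gaps with
\(s_{i-1}>2^\ell\) and \(a_i<C2^\ell\). Then
\(\E2^{N_\ell}\ll_{\theta,C}1\).
\end{lemma}

\begin{proof}
Put \(L=C2^\ell\). Given that a gap starts at \(j\), and given the past,
the gap takes each value with probability at most \(\theta/j\). Also
\(\Pp(a_i<L\mid t_i)\le1\wedge(L/(t_i+1))\le\sqrt{L/t_i}\). So the
conditional probability of \(a_i<L\) is at most
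\[
 \sqrt L\Bigl(\frac\theta j\sum_{t\le j}t^{-1/2}+j^{-1/2}\Bigr)
 \le p(j):=(2\theta+1)\sqrt{L/j}.
\]
The successive products of \(4^{\ind_{\{a_i<L\}}}/(1+3p(s_{i-1}))\), over
the gaps that start after \(2^\ell\), thus form a nonnegative
supermartingale. By Cauchy--Schwarz and Fatou's lemma,
\[
 \bigl(\E2^{N_\ell}\bigr)^2\le\E\prod_{j>2^\ell}\bigl(1+3p(j)\xi_j\bigr)
 \le\exp\Bigl(3\theta\sum_{j>2^\ell}\frac{p(j)}{j-1}\Bigr)\ll1.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:upper}
We have \(\E(1\wedge A)\ll_\theta\E(1\wedge Q)\).
\end{proposition}

\begin{proof}
Let \(\mathcal F_\ell\) be generated by the \(\xi_j\) with \(j\le2^\ell\)
and the marks of rank at most \(\ell\). Put
\(x_\ell=2^{-\ell}|K_\ell-\Sigma'_\ell|\), and take \(C=2\) in
Lemma~\ref{lem:late}. Only one gap of rank above \(\ell\) starts at or
before \(2^\ell\). Each further copy at most doubles a sumset, so
\[
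 A\le\sum_\ell2^{1+N_\ell}x_\ell .
\]
The variable \(N_\ell\) is independent of \(\mathcal F_\ell\).
Lemma~\ref{lem:stopping}(i) gives
\(\E(1\wedge A)\ll\E(1\wedge\sum x_\ell)\). By Lemma~\ref{lem:overlap} and
conditional Jensen, this is \(\ll\E(1\wedge Q')\). Now use
\eqref{eq:Qprime}.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

Here a copy has \emph{level} \(v\) if its length lies in \([2^{v-1},2^v)\).
We write \(B_v\) for the number of copies of level \(v\), and \(\Sigma_v\)
for the sumset of the copies of level at most \(v\).

\begin{lemma}[Second moment]\label{lem:second}
Fix the counts \(B_v\). Suppose that the lengths are independent and that a
copy of level \(v\) takes each value with probability at most
\(3\cdot2^{-v}\). Then \(|K_\ell-\Sigma_\ell|\ge2^\ell\rho_\ell/36\) with
probability at least \(3/4\).
\end{lemma}

\begin{proof}
Assume \(K_\ell\ne\varnothing\), and let \(\mu\) minimize \(\mathcal E\).
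List the lengths \(a_1,\ldots,a_{J_\ell}\) in order of level. Write
\(\tau_af(x)=f(x+a)\), and put \(f_0=\mu\) and
\(f_i=(f_{i-1}+\tau_{a_i}f_{i-1})/2\). Then
\begin{equation}\label{eq:l2}
 2^i\|f_i\|_2^2=2^{i-1}\|f_{i-1}\|_2^2
   +2^{i-1}\langle f_{i-1},\tau_{a_i}f_{i-1}\rangle .
\end{equation}
The inner product is an average of terms
\(\langle\mu,\tau_{a_i+y}\mu\rangle\), with shifts \(y\) independent of
\(a_i\). Suppose that \(a_i\) has level \(v\), and fix \(y\). If \(x\) lies
in a given \(v\)-cell, then \(x+a_i+y\) is confined to three intervals of
the same dyadic grid, at offsets depending only on \(y\). By
Cauchy--Schwarz,
\begin{equation}\label{eq:correlation}
 \E\langle\mu,\tau_{a_i+y}\mu\rangle
 \le3\cdot2^{-v}\cdot3\sum_{I\text{ a \(v\)-cell}}\mu(I)^2=9e_v(\mu).
\end{equation}
The sum of \(2^{i-1}\) over the copies of level \(v\) is
\(2^{J_v}-2^{J_{v-1}}\). Summing \eqref{eq:l2} therefore gives
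\[
 \E\|f_{J_\ell}\|_2^2\le9\cdot2^{-\ell}\mathcal E(\mu)
 =\frac{9}{2^\ell\rho_\ell}.
\]
The function \(f_{J_\ell}\) has total mass one and is supported on
\(K_\ell-\Sigma_\ell\). Hence
\(|K_\ell-\Sigma_\ell|\ge\|f_{J_\ell}\|_2^{-2}\), and Markov's inequality
completes the proof.
\end{proof}

We next discard the indices \(\ell\) for which the levels just below
\(\ell\) contain too many copies.

\begin{lemma}[Regular levels]\label{lem:regular}
Let the \(B_v\) be independent Poisson variables of means at most
\(\kappa\), and take any weights. Put
\[
 V_\ell=\sum_{v\le\ell}2^{(v-\ell)/2}B_v,\qquad
 \Gamma_\ell=\{V_\ell\le14\kappa\},\qquad
 Q_\Gamma=\sum_\ell\rho_\ell\ind_{\Gamma_\ell}.
\]
Then \(\E(1\wedge Q_\Gamma)\ge\frac14\E(1\wedge Q)\). If \(Q=\infty\) almost
surely, then \(\Pp(Q_\Gamma=\infty)\ge1/2\).
\end{lemma}

\begin{proof}
First restrict both series to finitely many \(\ell\). Adding one to \(B_v\)
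at most doubles \(\rho_\ell/(1+Q)\), by Lemma~\ref{lem:recursion}(i). The
Mecke formula gives
\[
 \E\frac{\rho_\ell V_\ell}{1+Q}
 \le\frac{2\kappa}{1-2^{-1/2}}\,\E\frac{\rho_\ell}{1+Q}
 \le7\kappa\,\E\frac{\rho_\ell}{1+Q}.
\]
Consequently
\[
 \E\frac{Q_\Gamma}{1+Q_\Gamma}\ge\E\frac{Q_\Gamma}{1+Q}
 \ge\frac12\,\E\frac Q{1+Q}.
\]
By monotone convergence, the inequality between the outer terms holds for
the series over \(\ell\ge r\), for any \(r\), with \(\infty/\infty=1\).
Taking \(r=0\) gives the first assertion. Letting \(r\to\infty\) gives the
second.
\end{proof}

\section{Invariant sizes and common sizes}\label{sec:sizes}

\subsection{One permutation}\label{sec:one}

\begin{proof}[Proof of Theorem~A]
By Proposition~\ref{prop:degree}, it suffices to treat the Poisson profile
\(Z\).

\emph{Upper bound.} A witness with total in \(K_\ell\) has total at least
\(2^\ell\). Each copy \(a\) in it belongs to
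\(K_\ell-\Sigma^{(\ell)}(Z\setminus a)\). Since \(A(Z\setminus a)\le A(Z)\),
\[
 \ind_{\{\Sigma\cap K\ne\varnothing,\ A\le1\}}
 \le\sum_\ell\sum_{a\in Z}\frac a{2^\ell}\,
 \ind_{\{a\in K_\ell-\Sigma^{(\ell)}(Z\setminus a)\}}
 \ind_{\{A(Z\setminus a)\le1\}}.
\]
The weight \(a\) cancels the denominator of the intensity \(\theta/a\) in
\eqref{eq:mecke}. Thus
\begin{equation}\label{eq:hit-upper}
 \Pp(\Sigma\cap K\ne\varnothing)\le\Pp(A>1)+\theta\,\E(A\ind_{\{A\le1\}})
 \le(1+\theta)\,\E(1\wedge A).
\end{equation}
Proposition~\ref{prop:upper} gives the upper bound. If \(Q<\infty\) almost
surely, apply this bound to \(K\cap[2^r,\infty)\) and let \(r\to\infty\). It
follows that \(\Sigma\cap K\) is almost surely finite.

\emph{Lower bound.} Thin the profile to intensity
\(\theta\log(1+1/j)\le\theta/j\). The level counts are now independent
Poisson variables of mean \(\kappa=\theta\log2\). Given these counts, the
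hypothesis of Lemma~\ref{lem:second} holds, since \(2/\log2<3\). Fix an
integer \(b\ge1\) with \(2^{b/2}\ge28\kappa\). Put
\(R_\ell=K_\ell-\Sigma_{\ell-b}\) if the copies of level at most \(\ell-b\)
have total at most \(2^{\ell-1}\), and \(R_\ell=\varnothing\) otherwise.
Here \(\Sigma_v=\{0\}\) for \(v\le0\).

On \(\Gamma_\ell\), that total is at most
\(2^{\ell-b/2}V_\ell\le2^{\ell-1}\). Moreover, there are at most
\(14\kappa2^{b/2}\) copies with levels in \((\ell-b,\ell]\). Deleting them
reduces \(\rho_\ell\) by a bounded factor, by
Lemma~\ref{lem:recursion}(i). Apply Lemma~\ref{lem:second} after this
deletion. For some \(c=c(\theta)>0\), it gives
\[
 \Pp\bigl(2^{-\ell}|R_\ell|\ge c\rho_\ell\ind_{\Gamma_\ell}
   \bigm|(B_v)\bigr)\ge\tfrac34 .
\]
The sum of \(\rho_\ell\ind_{\Gamma_\ell}\) over the failing indices
\(\ell\le r\) has conditional mean at most a quarter of the sum over all
\(\ell\le r\). By Markov's inequality, for every \(r\),
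\begin{equation}\label{eq:many}
 \Pp\Bigl(\sum_{\ell\le r}2^{-\ell}|R_\ell|
   \ge\frac c2\sum_{\ell\le r}\rho_\ell\ind_{\Gamma_\ell}
   \Bigm|(B_v)\Bigr)\ge\frac12 .
\end{equation}

The set \(R_\ell\) lies in \([2^{\ell-1},2^{\ell+1})\) and is determined by
the copies shorter than \(2^{\ell-1}\). Let \(E_\ell\) be the event that
some copy has its length in \(R_\ell\). On \(E_\ell\), the sumset meets
\(K_\ell\). Given the copies shorter than \(2^{\ell-1}\), the probability of
\(E_\ell\) is \(\gg2^{-\ell}|R_\ell|\). Apply Lemma~\ref{lem:stopping}(ii)
to even and odd \(\ell\) separately, and then use \eqref{eq:many} and
Lemma~\ref{lem:regular}. This gives
\[
 \Pp(\Sigma\cap K\ne\varnothing)
 \gg\E\Bigl(1\wedge\sum_\ell2^{-\ell}|R_\ell|\Bigr)
 \gg\E(1\wedge Q_\Gamma)\gg\E(1\wedge Q).
\]

\emph{Divergence.} Suppose that \(\Pp(Q=\infty)>0\). This is a tail event,
so it has probability one. Delete the copies of level at most \(v_0\). The
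series remains infinite, and the preceding argument applies to all large
\(\ell\). By Lemma~\ref{lem:regular} and \eqref{eq:many}, we have
\(\sum2^{-\ell}|R_\ell|=\infty\) with probability at least \(1/4\). By
Lemma~\ref{lem:stopping}(ii), the remaining copies then have infinitely many
totals in \(K\). The events that they do so decrease with \(v_0\). Their
intersection is a tail event of probability at least \(1/4\), and hence of
probability one.
\end{proof}

\subsection{Several permutations}

For \(x,y\in D_\ell\), let \(h(x,y)\) be the least \(v\) such that \(x\) and
\(y\) lie in the same \(v\)-cell. Reading \(2^{J_{-1}}\) as zero, put
\[
 G_\ell(h)=1+2^{-S_\ell}\sum_{v=h}^{\ell}(2^{J_v}-2^{J_{v-1}})2^{-v}
 \qquad(0\le h\le\ell).
\]
Given \(\theta_1,\ldots,\theta_m>0\), form \(G^{(1)},\ldots,G^{(m)}\) from
independent sequences \((B_v)\) with these parameters. Define
\[
 \frac1{C_\ell}=\min_\mu\sum_{x,y}\mu(x)\mu(y)
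   \prod_{i=1}^mG_\ell^{(i)}\bigl(h(x,y)\bigr),
\]
where \(\mu\) runs over the probability measures on \(K_\ell\). Take
\(C_\ell=0\) if \(K_\ell\) is empty.

\begin{theorem}[Common invariant sizes]\label{thm:several}
Let \(K\subseteq[1,n/2]\). The probability that independent Ewens
permutations of degree \(n\) and parameters \(\theta_1,\ldots,\theta_m\)
have a common invariant size in \(K\) is
\[
 \asymp\E\Bigl(1\wedge\sum_\ell C_\ell\Bigr),
\]
with constants depending only on \(m\) and the parameters. For every
\(K\subseteq\N\), the probability that the corresponding Poisson sumsets
have infinitely many common elements in \(K\) equals
\(\Pp(\sum_\ell C_\ell=\infty)\).
\end{theorem}

\begin{proof}
We use the following theorem of Lyons \cite{lyons}; see also \cite{bpp}.
Keep the edges of a finite rooted tree independently, and let \(p(w)\) be
the probability that the vertex \(w\) is joined to the root. For a set of
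leaves, let \(1/C\) be the least value of
\(\sum\mu(x)\mu(y)/p(w_{x,y})\) over probability measures on the set, where
\(w_{x,y}\) is the last common ancestor. Then some leaf in the set is joined
to the root with probability between \(C\) and \(2C\).

Given \((B_v)\), run a percolation on the tree of cells in each \(D_\ell\),
independently for different \(\ell\). Keep \(D_\ell\) with probability
\(1/G_\ell(\ell)\). If the parent of a \(v\)-cell is kept, keep that cell
with probability \(G_\ell(v+1)/G_\ell(v)\). Thus a \(v\)-cell is kept with
probability \(1/G_\ell(v)\). Let \(\mathcal T\subseteq\N\) consist of the
kept \(0\)-cells.

For \(\mu\) supported on \(K_\ell\), we have
\(\sum\mu(x)\mu(y)G_\ell(h(x,y))=1+\mathcal E(\mu)\). By
Lemma~\ref{lem:recursion}(ii) and Lyons's theorem, the conditional
probability that \(\mathcal T\) meets \(K_\ell\) lies in
\([\rho_\ell/2,\,2\rho_\ell]\). Theorem~A and the Borel--Cantelli lemmas now
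give, for every target,
\begin{equation}\label{eq:equivalence}
 \begin{aligned}
 i_\theta(n,K)&\asymp_\theta\Pp(\mathcal T\cap K\ne\varnothing)
   &&(K\subseteq[1,n/2]),\\
 \Pp(|\Sigma\cap K|=\infty)&=\Pp(|\mathcal T\cap K|=\infty)
   &&(K\subseteq\N).
 \end{aligned}
\end{equation}
Condition on all but one of the \(m\) random sets, and apply
\eqref{eq:equivalence} with their intersection with \(K\) as the target. In
\(m\) steps we replace them by independent sets
\(\mathcal T_1,\ldots,\mathcal T_m\). Given the environments,
\(\bigcap_i\mathcal T_i\) is a percolation in which a \(v\)-cell of
\(D_\ell\) is kept with probability \(1/\prod_iG^{(i)}_\ell(v)\). It meets
\(K_\ell\) with probability in \([C_\ell,2C_\ell]\), independently for
different \(\ell\). Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
The walk \(W_h=\alpha h+\sum_iS^{(i)}_h\) has drift
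\(\alpha-\sum_i(1-\theta_i\log2)\). Since \(G_\ell(0)\ge2^{-S_\ell}\) and
\(|K_\ell|\ll2^{\alpha\ell}\), the diagonal terms give
\(C_\ell\ll2^{W_\ell}\). If the drift is negative, then \(\sum C_\ell\)
converges almost surely.

Suppose that the drift is nonnegative. For large \(\ell\), the uniform
measure on \(K_\ell\) gives each \(h\)-cell mass \(O(2^{\alpha(h-\ell)})\).
Also \(G_\ell(h)\le2\sum_{v=h}^\ell2^{S_v-S_\ell}\). Hence
\[
 \frac1{C_\ell}\ll U_\ell:=\sum_{h\le\ell}2^{W_h-W_\ell}Y_h,\qquad
 Y_h=\prod_{i=1}^m\sum_{v\ge h}2^{S_v^{(i)}-S_h^{(i)}}.
\]
Each \(S^{(i)}\) has negative drift, so \(\E Y_0^\epsilon<\infty\) for some
\(0<\epsilon<1\). The variable \(Y_h\) has the law of \(Y_0\) and is
independent of the walks up to time \(h\).

For \(R>0\), let \(\tau=\tau_R\) be the first time at which \(W_h\ge R\).
It is almost surely finite. By Jensen's inequality we can fix \(M>0\) with
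\(g=\E2^{\epsilon(W_1\wedge M)}>1\). The bounded process
\(2^{\epsilon(W_h\wedge(R+M))}\) has conditional mean increment at least
\((g-1)2^{\epsilon W_h}\) while \(h<\tau\). Therefore
\[
 (g-1)\,\E\sum_{h<\tau}2^{\epsilon W_h}\le2^{\epsilon(R+M)}.
\]
Subadditivity of \(x^\epsilon\) and the strong Markov property give
\[
 \E U_\tau^\epsilon\le\E Y_0^\epsilon
 \Bigl(1+2^{-\epsilon R}\,\E\sum_{h<\tau}2^{\epsilon W_h}\Bigr)\ll1,
\]
uniformly in \(R\). By Fatou's lemma, \(\liminf_{R\to\infty}U_{\tau_R}\) is
almost surely finite. Thus \(C_\ell\) does not tend to zero, and
Theorem~\ref{thm:several} applies.
\end{proof}

\section{Divisors in blocks}\label{sec:divisors}

In this section \(\theta=1\), cells are real intervals, and \(|\cdot|\)
denotes Lebesgue measure on sets of reals. Call \(K\) \emph{full} if it is
as in Theorem~B(i), and \emph{admissible} if it is as in Theorem~B(ii).
Constants may depend on \(C_0\) in the admissible case.

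\subsection{The model}

Let \(\mathbf n=\prod_pp^{m_p}\) be a formal product with independent
exponents, where \(\Pp(m_p\ge j)=p^{-j}\). Let \(\mathcal D\) be the set of
logarithms of its finite divisors. By the Davenport--Erd\H os theorem
\cite{de}, the lower density of \(\mathcal M(K)\) is the limit, as
\(y\to\infty\), of the density of \(\mathcal M(K\cap(0,y])\). It therefore
equals \(\Pp(\mathcal D\cap K\ne\varnothing)\).

If \(\mathcal D\cap K\) is almost surely finite, this probability is less
than one. Indeed, choose \(y\) such that
\(\mathcal D\cap K\subseteq(0,y]\) with positive probability. On this event,
removing the primes \(p\le e^y\) from \(\mathbf n\) leaves no divisor with
logarithm in \(K\). The modified product has the law of \(\mathbf n\)
conditioned on an event of positive probability. For part~(ii) it thus
suffices to show that \(\mathcal D\cap K\) is almost surely finite when
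\(Q\) is, and almost surely infinite when \(Q\) is.

Write \(m_p=\sum_{j\ge1}jZ_{p,j}\), with independent
\(Z_{p,j}\sim\operatorname{Pois}(1/(jp^j))\). Let \(X\) be the Poisson
process with \(Z_{p,1}\) points at \(\log p\) for each odd prime. Denote its
intensity by \(\nu\). The sumset of \(X\) is contained in \(\mathcal D\).
The remaining prime factors multiply the number of translates of this
sumset by at most
\[
 \Omega=2^{Z_{2,1}}\prod_p\prod_{j\ge2}(j+1)^{Z_{p,j}},
\]
which is independent of \(X\) and has finite mean.

Let \(q\) denote a prime power and \(\Lambda\) von Mangoldt's function. The
prime number theorem, with its classical error term, gives for bounded
intervals \(I\subseteq[y,\infty)\) and \(y\ge1\)
\begin{equation}\label{eq:pnt}
 \nu(I)=\int_I\frac{dx}x+O(y^{-40}),\qquad
 \sum_{\log q\in I}\frac{\Lambda(q)}q=|I|+O(y^{-40}).
\end{equation}

\subsection{Upper bounds}

Let \(\mathcal D^{(\ell)}\subseteq\mathcal D\) come from the divisors
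composed of primes with \(\log p<2^{\ell+1}\). Put
\[
 F_\ell=K_\ell-\mathcal D^{(\ell)},\qquad
 A_r=\sum_{\ell\ge r}2^{-\ell}|F_\ell|.
\]

\paragraph{From divisors to translates.}
If \(d\mid\mathbf n\) and \(\log d\in K_\ell\), then
\(\sum_{q\mid d}\Lambda(q)\ge2^\ell\), and each such \(q\) satisfies
\(\log q\in F_\ell(\mathbf n/q)\). The event \(q\mid\mathbf n\) has
probability \(1/q\). Given this event, \(\mathbf n/q\) has the law of
\(\mathbf n\). As in \eqref{eq:hit-upper},
\begin{equation}\label{eq:divisor-hit}
 \Pp\bigl(\mathcal D\cap K\cap[2^r,\infty)\ne\varnothing\bigr)
 \le\Pp(A_r>1)+\sum_{\ell\ge r}2^{-\ell}\,
 \E\Bigl(\ind_{\{A_r\le1\}}\sum_{\log q\in F_\ell}\frac{\Lambda(q)}q\Bigr).
\end{equation}
If \(K\) is full, every component of \(F_\ell\) has length at least one.
The inner sum is then \(O(|F_\ell|)\), so
\begin{equation}\label{eq:full-hit}
 \Pp(\mathcal D\cap K\ne\varnothing)\ll\E(1\wedge A_0).
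\end{equation}

Let \(K\) be admissible. The sum of \(\Lambda(q)\) over \(q\mid\mathbf n\)
with \(\log q<2^{\ell/2}\) has mean \(O(2^{\ell/2})\). Outside an event of
probability \(O(2^{-r/2})\), it is at most \(2^{\ell-1}\) for all
\(\ell\ge r\). At the cost of this error and a factor of two, we may keep
only the terms \(\log q\ge2^{\ell/2}\) in \eqref{eq:divisor-hit}. The set
\(F_\ell\) is a union of at most \(C_02^\ell\,\#\mathcal D^{(\ell)}\)
intervals, and \(\E\,\#\mathcal D^{(\ell)}\ll2^\ell\) by Mertens' estimate.
Applying \eqref{eq:pnt} to each component gives
\begin{equation}\label{eq:thin-hit}
 \Pp\bigl(\mathcal D\cap K\cap[2^r,\infty)\ne\varnothing\bigr)
 \ll\E(1\wedge A_r)+2^{-r/2}.
\end{equation}

\paragraph{Real marks.}
Use the gaps of Section~\ref{sec:upper}, but take \(a_i\) uniform on the
real interval \([0,t_i+1)\). These marks form a Poisson process of intensity
\(dx/\max(1,\lfloor x\rfloor)\), which is at least \(dx/x\) on
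\([1,\infty)\). Put \(x_p=\exp(\sum_{p'\le p}1/p'-M)\), where
\(M=0.26\ldots\) is Mertens' constant. Define \(\psi(x)=x\) for
\(x\le x_2\), and \(\psi(x)=\log p\) for \(x_{p^-}<x\le x_p\), where \(p^-\)
is the prime before \(p\). Then \(\psi\) carries \(dx/x\) on
\((x_2,\infty)\) to \(\nu\), and
\begin{equation}\label{eq:psi}
 |\psi(x)-x|\ll(1+x)^{-40}.
\end{equation}
We may therefore couple the processes so that the points of \(X\) are among
the \(\psi(a_i)\), with \(\Omega\) independent of the marked gaps. Fix an
integer \(C\) such that \(\psi(x)<2^{\ell+1}\) implies \(x<C2^\ell\).

The marks of rank at most \(v\), and their images under \(\psi\), have total
\(O(2^v)\). Suppose that \(F\) lies in an interval of length \(O(2^v)\) and
that \(t<2^v\). The proof of \eqref{eq:overlap}, with intervals of length
\(t+1\) in place of runs, gives
\begin{equation}\label{eq:real-overlap}
 \frac1{t+1}\int_0^{t+1}|F\cap(F-x)|\,dx\ge\frac{|F|^2}{C_12^v}
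\end{equation}
for an absolute constant \(C_1\). Hence Lemma~\ref{lem:overlap} holds for
the real marks, with \(2C_1\) in place of \(12\). The proof of
Lemma~\ref{lem:late} is unchanged.

\paragraph{Full sets.}
Define \(A^*\) by \eqref{eq:A}, using the sumset of the marks
\(a_i<C2^\ell\) in the \(\ell\)-th term. The proof of
Proposition~\ref{prop:upper} gives \(\E(1\wedge A^*)\ll\E(1\wedge Q)\). Put
\(\Delta=\sum_i|\psi(a_i)-a_i|\). Applying \(\psi\) moves every total by at
most \(\Delta\). The sets occurring in \(A^*\) have components of length at
least one, so
\[
 A_0\le\Omega\,(1+2\Delta)A^* .
\]
Adding a mark at most doubles \(1\wedge A^*\). By \eqref{eq:mecke} and
\eqref{eq:psi}, we have
\(\E\bigl(\Delta(1\wedge A^*)\bigr)\ll\E(1\wedge A^*)\). Hence
\(\E(1\wedge A_0)\ll\E(1\wedge Q)\). With \eqref{eq:full-hit}, this proves
the upper bound in Theorem~B(i).

\paragraph{Admissible sets.}
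The blocks may now be much shorter than \(\Delta\), so we run the recursion
with the values \(\psi(a_i)\). When gap \(i\), of rank \(v\), is added in
the proof of Lemma~\ref{lem:overlap}, the current set \(F\) is a union of
\(O(2^{v+i})\) intervals. For \(x\ge2^{v/4}\) we have
\(|\psi(x)-x|\ll2^{-10v}\). For fixed \(y\in F\), membership of \(y+x\) and
of \(y+\psi(x)\) in \(F\) can differ only when \(y+x\) is within this
distance of an endpoint. Such \(x\) have measure \(O(2^{i-9v})\). The range
\(x<2^{v/4}\) contributes at most \(2^{v/4}|F|\) to the integral in
\eqref{eq:real-overlap}. Therefore
\[
 \E\bigl|F\cap(F-\psi(a_i))\bigr|\ge\frac{|F|^2}{C_12^v}-\epsilon_i|F|,
 \qquad \epsilon_i=\frac{2^{v/4}}{t_i+1}+C_22^{i-9v},
\]
for a constant \(C_2\). Enlarge \(C_1\) so that the normalized size
\(x=|F|/(2C_12^v)\) is always at most one. The bound in \eqref{eq:step}
becomes \((2+\epsilon_i)x-2x^2\le(1+\epsilon_i)\varphi(x)\). Since
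\(\varphi(\lambda x)\le\lambda\varphi(x)\) for \(\lambda\ge1\), the
induction gives
\begin{equation}\label{eq:thin-overlap}
 \E\bigl(x_\ell\bigm|(\xi_j)\bigr)
 \le2C_1\rho'_\ell\prod_i(1+\epsilon_i),\qquad
 x_\ell=2^{-\ell}|K_\ell-\Sigma'_\ell|,
\end{equation}
where \(\Sigma'_\ell\) is now formed from the \(\psi(a_i)\).

The product is almost surely finite. A gap from \(j\) to \(j+t\) has
probability at most \(1/(j(j+t))\), so the first terms of the
\(\epsilon_i\) have total mean
\[
 \ll\sum_{j,t\ge1}\frac1{jt(j+t)^{3/4}}\le\sum_{j,t\ge1}(jt)^{-11/8}<\infty.
\]
The second terms have sum \(\ll\sum_v2^{B'_1+\cdots+B'_v-9v}\), which has
finite mean.

Suppose that \(Q<\infty\) almost surely. Then \(Q'<\infty\), and
\eqref{eq:thin-overlap} gives \(\sum x_\ell<\infty\) almost surely. We have
\(A_r\le\Omega\sum_{\ell\ge r}2^{1+N_\ell}x_\ell\). By
Lemmas~\ref{lem:stopping}(i) and~\ref{lem:late},
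\(\E(1\wedge A_r)\to0\) as \(r\to\infty\). Now \eqref{eq:thin-hit} shows
that \(\mathcal D\cap K\) is almost surely finite.

\subsection{Lower bounds}

We follow Sections~\ref{sec:lower} and~\ref{sec:one} with the process \(X\)
as the profile. Every level contains an odd prime logarithm, and by
\eqref{eq:pnt} the level counts have means \(\log2+O(2^{-40v})\). By
\eqref{eq:compare} we may use these counts as the \(B_v\).
Lemma~\ref{lem:regular} applies with an absolute \(\kappa\). Keep only the
longest interval \(I_k\) in each \(K\cap[k,k+1)\), and let \(\eta_k\) be its
length. By Lemma~\ref{lem:recursion}(i), this reduces each \(\rho_\ell\) by
a factor of at most \(C_0\).

In the proof of Lemma~\ref{lem:second}, start from the density
\(f_0=\sum_k\mu(k)\ind_{I_k}/\eta_k\). It satisfies
\(\|f_0\|_2^2=e_0(\mu)\). For a fixed shift \(y\), the function
\(x\mapsto\langle f_0,\tau_{x+y}f_0\rangle\) is a sum over pairs \((k,k')\)
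of unimodal functions. The function for \((k,k')\) has height at most
\(\mu(k)\mu(k')/\sqrt{\eta_k\eta_{k'}}\). On \([2^{v-1},2^v)\), only
\(O(2^v)\) values of \(k-k'\) contribute, so the contributing heights have
sum \(O(2^ve_0(\mu))\). Apply \eqref{eq:pnt} to the superlevel sets of these
functions, and bound the integral against \(dx/x\) as in
\eqref{eq:correlation}. For a point \(a\) of level \(v\) we obtain
\[
 \E\langle f_0,\tau_{a+y}f_0\rangle\ll e_v(\mu)+2^{-39v}e_0(\mu).
\]
If \(K\) is full, then \(e_0(\mu)\le2^ve_v(\mu)\). Thus
Lemma~\ref{lem:second} holds with another absolute constant. If \(K\) is
admissible, it holds with its constant multiplied by \(O(\Xi)\), where
\[
 \Xi=1+\sum_v2^{J_v-39v}
\]
depends only on the counts and is almost surely finite. Define \(R_\ell\) as
in Section~\ref{sec:one}. Then \eqref{eq:many} holds, with \(c\) replaced by
\(c/\Xi\) in the admissible case.

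If \(K\) is full, \(R_\ell\) is a union of intervals of length at least one
in \([1,\infty)\). Bertrand's postulate and \eqref{eq:pnt} give
\(\nu(R_\ell)\gg2^{-\ell}|R_\ell|\). The lower bound in the proof of
Theorem~A now gives
\(\Pp(\mathcal D\cap K\ne\varnothing)\gg\E(1\wedge Q)\). This proves
Theorem~B(i).

If \(K\) is admissible, \(R_\ell\) is a union of at most
\(2^{\ell+J_\ell}\) intervals. By \eqref{eq:pnt},
\[
 \nu(R_\ell)\ge2^{-\ell-1}|R_\ell|-O(2^{J_\ell-39\ell}),
\]
and the errors are almost surely summable. Suppose that \(Q=\infty\) almost
surely, and delete any finite number of levels. By Lemma~\ref{lem:regular}
and \eqref{eq:many}, we have \(\sum\nu(R_\ell)=\infty\) with probability at
least \(1/4\). The divergence argument in the proof of Theorem~A shows that
the sumset of \(X\) almost surely has infinitely many elements in \(K\).
This proves Theorem~B(ii).\qed

\begin{proof}[Proof of Corollary~\ref{cor:erdos}]
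The differences \(\log n_{k+1}-\log n_k\) are bounded above and below by
positive constants. Hence there are \(s\in\N\) and \(c',C'>0\) such that,
for large \(\ell\), every \(s\)-cell in \(D_\ell\) has average weight between
\(c'\delta_{2^{\ell+s}}\) and \(C'\delta_{2^{\ell-s}}\). Setting
\(B_1=\cdots=B_s=0\) changes \(\rho_\ell\) by a factor of at most
\(2^{J_s}\), and it makes these averages the values of the \(s\)-cells. By
monotonicity and the last row of Table~\ref{tab:examples},
\[
 1\wedge2^{J_\ell}\delta_{2^{\ell+s}}\ll\rho_\ell
 \ll1\wedge2^{J_\ell}\delta_{2^{\ell-s}},
\]
with random constants independent of \(\ell\). The sequence
\((J_{\ell+s}-J_s)_\ell\) has the law of \((J_\ell)_\ell\), so the shifts by
\(s\) do not affect almost-sure divergence. Apply Theorem~B(ii).
\end{proof}

\section{Comparison with earlier results}\label{sec:earlier}

For a target consisting of one point or one interval, the reduction to the
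mean size of a sumset is due to Ford \cite{ford} and to Eberhard, Ford, and
Green \cite{efg}. Burnette \cite{burnette} extended it to the Ewens law.
Those papers bound a sumset from above by covering it with translates of a
smaller one, cut at a single scale. Lemma~\ref{lem:overlap} accumulates the
overlaps at all scales and in all cells, which is what a general target
requires. The second-moment method of Lemma~\ref{lem:second} goes back to
Maier and Tenenbaum \cite{mt}. For one point and \(\theta=1\), Green and
Sawhney \cite{gs} obtain an asymptotic formula, which is more precise than
\eqref{eq:point}.

Pemantle, Peres, and Rivin \cite{ppr} showed that four uniform permutations
have no common proper invariant size with probability bounded below.
Eberhard, Ford, and Green \cite{efg-invariable} showed that three fail, and
Brito, Fowler, Junge, and Levy \cite{brito} introduced the Ewens version of
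the problem. These thresholds are those expected of random fractals of
dimension \(\theta\log2\). Equation~\eqref{eq:equivalence} is a precise form
of that analogy, in which the fluctuations of the cycle counts appear as a
random environment.

The notion of intersection-equivalence, and the device of replacing one
random set at a time, are due to Peres \cite{peres}. Quadratic recursions
like \eqref{eq:step} appear in the work of Lyons \cite{lyons} and in that of
Peres and Solomyak \cite{ps} on projections of random Cantor sets. In those
models distinct branches are independent, whereas here all branches use the
same lengths. The coupling of prime logarithms with a Poisson process in
Section~\ref{sec:divisors} follows Arratia \cite{arratia}. The history of
Erd\H os's problem is surveyed in \cite{survey}.

\section{Further questions}

Theorem~B(ii) concerns block sequences and does not characterize arbitrary
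Behrend sequences. If the number of blocks in a unit interval is unbounded,
their positions can be adapted to the logarithms of small primes. How fast
may this number grow before a criterion must take account of the primes
themselves? For short blocks, how small may the nonzero \(\eta_k\) be if the
density estimate in Theorem~B(i) is to remain true?

For which families of targets does \(i_\theta(n,K)\) have an asymptotic
equivalent? Estimates up to constants cannot compare neighboring sizes. In
particular, they leave open Cameron's conjecture that
\(\lim_{n\to\infty}i_1(n,\{k\})\) decreases with \(k\); see \cite{bw}.

\section{Disclosure of AI use}

This paper was written by an AI system. Its proofs have not been refereed
or formally verified.

\end{document}
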